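\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\calclayout

\newcommand{\F}{\mathbb{F}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\acz}{\ensuremath{\mathrm{AC}^0}}
\newcommand{\acp}{\ensuremath{\mathrm{AC}^0[\oplus]}}
\newcommand{\ncp}{\ensuremath{\mathrm{NC}^0[\oplus]}}
\newcommand{\qncp}{\ensuremath{\mathrm{QNC}^0[\oplus]}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Decoding up to capacity by shallow circuits]{Decoding up to capacity by shallow circuits with parities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that codes of constant rate can be decoded from worst-case errors in constant depth.
For every rate $R$ and every $\eps>0$, there are codes over an alphabet of constant size that deterministic polynomial-size \acp{} circuits list decode from a $(1-R-\eps)$-fraction of errors, with constant list size.
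These codes are sampled in randomized polynomial time.
For unique decoding we give explicit binary codes of rate arbitrarily close to~$1$, decoded from a constant fraction of errors by \acp{} circuits with $n^{1+\xi}$ wires, for any fixed $\xi>0$.
Earlier decoders for asymptotically good codes had at least logarithmic depth.
By contrast, Bri\"et, Buhrman, Castro-Silva and Neumann proved that \ncp{} circuits cannot decode any code.

The unique decoder computes in one step an order in which the erasures of an expander code can be filled in.
The list decoder spreads a guess of constant size along random walks in a tower of expanders, using many parity checks that are each very weak.
\end{abstract}

\maketitle

\section{Introduction}

How little parallel time does it take to correct errors?
Since the work of Zyablov and Pinsker~\cite{ZP74} and of Sipser and Spielman~\cite{SS96}, it has been known that some codes of constant rate can be decoded from a constant fraction of errors in $O(\log n)$ rounds, each of which removes a constant fraction of the remaining errors.
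With gates of bounded fan-in, logarithmic depth cannot be avoided.
With gates of unbounded fan-in one may hope for constant depth, and a parity gate is a natural one to allow, as it computes a bit of the syndrome.

Bri\"et, Buhrman, Castro-Silva and Neumann~\cite{BBCN} studied decoding in this model.
They proved that parity gates and bounded-fan-in gates do not suffice for any code.
They also gave a constant-depth quantum circuit with parity gates that list decodes the Hadamard code, whose rate is exponentially small, and asked which other codes shallow quantum circuits can decode.
We show that such circuits can reach the optimal trade-off between rate and error fraction, and that classical circuits already do so once unbounded AND and OR gates are available.

\subsection{Error models}
All alphabets have the form $\Sigma=\F_2^s$, and a \emph{code} is an $\F_2$-linear subspace $C\subseteq\Sigma^n$.
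Its \emph{rate} is $\dim C/(sn)$ and its \emph{redundancy} is $sn-\dim C$.
Errors are always adversarial.

Given lists $S_1,\dots,S_n\subseteq\Sigma$, a word $x$ \emph{misses} the $i$-th list if $x_i\notin S_i$.
It is \emph{$\rho$-close} to the lists if it misses at most $\rho n$ of them.
A code is \emph{$(\rho,\ell,L)$-list recoverable} if at most $L$ codewords are $\rho$-close to any given lists of size at most~$\ell$.
The case $\ell=1$ is list decoding.
A code of rate $R$ cannot be list decoded with short lists beyond radius $1-R$, the \emph{list-decoding capacity} for large alphabets, and cannot be uniquely decoded beyond $(1-R)/2$.

\subsection{Circuits}
Circuits in \acz{} have constant depth and polynomial size, with NOT gates and unbounded-fan-in AND and OR gates.
Size is the number of wires.
Adding unbounded-fan-in parity gates gives \acp{}.
In \ncp{} only the parity gates may have unbounded fan-in, and \qncp{} is its quantum analogue, as in~\cite{BBCN}.
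We have $\acp\subsetneq\mathrm{TC}^0\subseteq\mathrm{NC}^1$.

A linear code is encoded by one layer of parity gates, and the message can be taken to appear among the bits of the codeword.
A decoder therefore only has to output codewords.
Lists are presented to a circuit by their indicator vectors.

\section{Our results}

Throughout, $n$ tends to infinity with the other parameters fixed, and $\log$ is to base~$2$.

\subsection{Unique decoding}

\begin{theorem}[Decoding good codes in \acp]\label{thm:unique}
For all $\gamma,\xi>0$ there is a $\delta>0$ such that the following holds for all large~$n$.
There is a code $C\subseteq\F_2^n$ of rate at least $1-\gamma$ that is encoded, and decoded from any $\delta n$ errors, by \acp{} circuits of size $n^{1+\xi}$.
The code and the circuits can be constructed in deterministic polynomial time.
\end{theorem}

Over larger alphabets the radius can be made nearly optimal.

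\begin{corollary}\label{cor:singleton}
Let $0<R<1$, $0<\eps<1-R$ and $\xi>0$.
There are explicit codes of rate at least $R$, over an alphabet of constant size, that are decoded from a $(1-R-\eps)/2$ fraction of errors by \acp{} circuits of size $n^{1+\xi}$.
\end{corollary}

\subsection{List decoding}
Our main result is the following.

\begin{theorem}[List decoding up to capacity in \acp]\label{thm:list}
Let $0<R<1$, $0<\eps<1-R$ and $\ell\geq1$.
There are constants $s$ and $L$ such that, for all large $n$, there are a code $C\subseteq(\F_2^s)^n$ of rate at least $R$ and a deterministic \acp{} circuit with the following property.
Given any lists of size at most $\ell$, the circuit outputs at most $L$ codewords, which include every codeword that is $(1-R-\eps)$-close to the lists.

The depth is an absolute constant, and $s$ can be taken arbitrarily large.
The code and the circuit can be sampled in polynomial time, with failure probability at most $2^{-n}$.
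\end{theorem}

\begin{corollary}[Binary codes]\label{cor:binary}
For every $\eps\in(0,1/2)$ there is a family of binary codes of rate $\Omega(\eps^3)$ that are list decoded from a $(1/2-\eps)$-fraction of errors, with constant list size, by \acp{} circuits.
\end{corollary}

Constant-depth quantum circuits with fan-out compute OR exactly~\cite{TT13}, and fan-out can be built from classical parity gates~\cite[Section~6]{BBCN}.
So each of these decoders is also a \qncp{} circuit that never errs, and \qncp{} list decodes up to capacity.

\subsection{Related results and discussion}

To our knowledge, no asymptotically good code was known to have a constant-depth decoder for worst-case errors, even with majority gates.
Goldwasser, Gutfreund, Healy, Kaufman and Rothblum~\cite{GGHKR} gave constant-depth decoders for codes of polynomially small rate.
For random errors one can decode blocks of logarithmic length separately, see~\cite{LHT}, but such a code has distance $O(\log n)$.
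Constant-depth \emph{encoders} for good codes are well understood~\cite{GHKPV}.

List decoding up to capacity in polynomial time is due to Guruswami and Rudra~\cite{GR08}.
The closest work on depth is that of Dikstein, Hopkins, Impagliazzo and Pitassi~\cite{DHIP}.
They used high-dimensional expanders to obtain the first good codes that can be list decoded in depth $O(\log n)$ with bounded fan-in.
Their decoder is randomized, and the rate at radius $1/2-\eps$ is $\exp(-O(1/\eps^3))$.
Our decoders are deterministic and have constant depth, so they are in particular in $\mathrm{NC}^1$.
They reach rate $\Omega(\eps^3)$ for binary codes and capacity for large alphabets.
In other respects their result is stronger: the codes are explicit, the decoder has near-linear size, and the lists have size $\tilde O(1/\eps^2)$.
In Theorem~\ref{thm:list}, the constants $s$ and $L$ and the exponent of the circuit size grow quickly with $\ell$ and $1/\eps$.

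The unbounded AND and OR gates cannot be dropped from our decoders.
By~\cite[Theorem~2.1]{BBCN}, an \ncp{} decoder for any code succeeds with vanishing probability even under random noise, and Lu, He and Tang~\cite{LHT} proved that this probability is exponentially small.
Also, by an argument of Sudan (see~\cite[Section~2.3]{BBCN}), Corollary~\ref{cor:binary} cannot be extended to $\eps=1/(\log n)^{\omega(1)}$ at any rate.

\subsection{Future directions}
The only random ingredient of Theorem~\ref{thm:list} is Lemma~\ref{lem:thin}, and an explicit version of that lemma would make the codes explicit.
We do not know whether the decoders can do without parity gates, or whether good quantum codes have constant-depth decoders for worst-case errors.

\section{Techniques}

We use two principles repeatedly.
First, a constant-degree graph has only polynomially many walks of length $O(\log n)$, so a shallow circuit can inspect all of them at once.
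Second, an intersection of codes has at most the sum of their redundancies, so each stage of a decoder can be given its own parity checks.

\subsection{Locating errors and ordering erasures}
The unique decoder has three stages.
A constant number of rounds of Z\'emor's algorithm~\cite{Zem} lowers the error fraction to $1/\operatorname{polylog} n$.
Next, the decoder finds a set of $o(n)$ positions that contains all remaining errors.
For this we use the nested codes that Kumar and Mon~\cite{KM} introduced for relaxed local correction, in the expander-based form of Cohen and Yankovitz~\cite{CY}.
Finally, these positions are erased and filled in.

The usual erasure decoder for expander codes takes $\log n$ rounds.
We show that an order in which to fill in the erasures can be read off from approximate counts of walks.
Given the order, each erased bit is a sum over polynomially many paths, which is a single parity gate.

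\subsection{Propagating a guess}
As in~\cite{GI02,HRW,FRW}, the transformation of Alon, Edmonds and Luby~\cite{AEL} reduces list decoding up to capacity to list recovery of high-rate codes, and it is enough to recover each codeword approximately.
We guess the codeword at one place and propagate the guess along paths, a strategy used for direct product codes in~\cite{DHKLT,DHIP}.

The difficulty at high rate is that a symbol is determined only by several other symbols together.
Propagation then branches into a tree of polynomial size, and such a tree is likely to contain an error.
To avoid branching we group coordinates into pairs, pairs of pairs, and so on, along the edges of expanders.
Similar hierarchies appear in~\cite{INW,GI03}.
If the local solution spaces at the top have bounded dimension, then at some level the dimension stops growing, and there one half of a typical tuple determines the other half.
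This pigeonhole step resembles correlation rounding~\cite{BRS}.

Each coordinate lies in very many tuples, so at high rate each tuple can only carry a very weak check.
The main point is that random weak checks still bound the \emph{average} dimension of the solution spaces, by a constant that does not depend on the height of the hierarchy.

\subsection{Standard tools}\label{sec:tools}

\emph{Decision trees.}
A function with a decision tree of depth $O(\log n)$ has a DNF of size $n^{O(1)}$.
This applies to every function of $O(\log n)$ bits.

\emph{Approximate counting}~\cite{Sto,Ajt}.
For every fixed $\xi>0$ there are polynomial-time constructible \acz{} circuits that, given a string $z$ of Hamming weight $|z|$, output a number in $[\,|z|,(1+\xi)|z|\,]$.
The depth and the exponent of the size are absolute constants.
We take $\xi=1$ unless we say otherwise.

\emph{Expanders} (see~\cite[Chapter~4]{Vad}).
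There are absolute constants $c,D_0>0$ with the following property.
For every $M$ and every power of two $D\geq D_0$, one can construct in time $\mathrm{poly}(M,D)$ a $D$-regular multigraph on $M$ vertices whose normalized adjacency matrix has norm at most $\lambda=D^{-c}$ on the vectors of mean zero.
(Take powers of a constant-degree family that exists in all sizes.)
By a \emph{bipartite expander} we mean the double cover of this graph.
If $X$ and $Y$ lie on opposite sides, then the $X\times Y$ block of its adjacency matrix has norm at most
\begin{equation}\label{eq:mixing}
D\big(\sqrt{|X||Y|}/M+\lambda\big).
\end{equation}
If $X$ has density $\sigma$, then Chebyshev's inequality shows that the fraction of vertices on the other side with more than $(\sigma+\alpha)D$ edges into $X$ is at most
\begin{equation}\label{eq:sampling}
\lambda^2\sigma/\alpha^2.
\end{equation}

\emph{Tanner codes.}
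Let $C_0\subseteq\Sigma^D$ be a code, and let $D$ divide $n$.
The Tanner code $T_n(C_0)\subseteq\Sigma^n$ consists of the assignments to the $n$ edges of the bipartite expander of degree $D$ that form a word of $C_0$ around every vertex.
Its redundancy is at most $2n/D$ times that of $C_0$.

\emph{Shortening.}
Forcing some coordinates to be zero and deleting them does not increase the redundancy, and a decoder can reinsert the zeros.
So, at the cost of a factor two in the relative redundancy, we may assume that block lengths are powers of two.

\section{Warm-up: Erasures}

We begin with erasures, for which ordinary expander codes work.

\begin{lemma}[Erasure decoding]\label{lem:erasure}
Let $\beta\in(0,1)$ and $D$ be constants such that $\lambda\leq\beta/16$ and $\theta=\beta D/4$ is an integer.
Let $C_0\subseteq\F_2^D$ have distance at least $\beta D$, and let $n$ be a power of two.
Then $T_n(C_0)$ is decoded from any $\beta^2n/16$ erasures by an \acp{} circuit of size $n^{O(\log D)}$, whose depth is an absolute constant.
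\end{lemma}

\begin{proof}
Let $U$ be the set of vertices that meet at least $\beta D$ erased edges.
It has density at most $\beta/16$ on each side.
By~\eqref{eq:mixing}, the adjacency matrix $A_U$ of the subgraph induced on $U$ has norm at most $\beta D/8=\theta/2$.
The number of walks of length $j$ inside $U$ that start at $v\in U$ is therefore
\[
w_j(v)=(A_U^j\mathbf 1)(v)\leq(\theta/2)^j\sqrt n .
\]
Put $m=\log n$ and $\varphi=\sum_{j=0}^m\theta^{-j}w_j$.
Then $1\leq\varphi\leq2\sqrt n$.
Since $\theta^{-m-1}w_{m+1}\leq1=w_0$, we also have
\begin{equation}\label{eq:super}
A_U\varphi\leq\theta\varphi\qquad\text{pointwise on }U.
\end{equation}

The integer $\theta^m\varphi(v)$ is the weight of a string of at most $(m+1)D^m$ bits, each of which says that a fixed walk stays in $U$.
By approximate counting and rounding, we can compute integer \emph{heights} $h(v)$ with
\[
\varphi(v)/2<2^{h(v)}\leq2\varphi(v)\qquad(v\in U).
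\]
These lie between $0$ and $\log n$.
Set $h(v)=-1$ for $v\notin U$.

Let $F_v$ be the set of erased edges at $v$ whose other endpoint has height at least $h(v)$.
We claim that $|F_v|<\beta D$.
For $v\notin U$ this follows from the definition of $U$.
For $v\in U$, each such endpoint $u$ lies in $U$ and has $\varphi(u)>\varphi(v)/4$.
So~\eqref{eq:super} gives $|F_v|<4\theta=\beta D$.

For an erased edge $f$, let $v(f)$ be its endpoint of smaller height, taking the left one in case of a tie.
Then $f\in F_{v(f)}$.
By the distance of $C_0$, there is a set $R(f)$ of edges at $v(f)$, disjoint from $F_{v(f)}$ and determined by it, such that every codeword $x$ satisfies
\[
x_f=\sum_{g\in R(f)}x_g .
\]
If $g\in R(f)$ is erased, then its other endpoint is lower than $v(f)$, so $h(v(g))<h(v(f))$.
Repeated substitution thus ends after at most $\log n+2$ steps, and gives
\[
x_f=\sum x_{f_k}.
\]
Here the sum is over all chains $f=f_0,f_1,\dots,f_k$ such that $f_i$ is erased and $f_{i+1}\in R(f_i)$ for $i<k$, while $f_k$ is not erased.
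Consecutive edges of a chain share a vertex, so there are $n^{O(\log D)}$ candidate chains.
Each candidate is checked by one AND gate, and one parity gate adds up the results.
\end{proof}

\section{Unique decoding}

\subsection{Reducing the error fraction}
We state the first stage for lists, since we will use it again in that form.

\begin{lemma}[Error reduction]\label{lem:reduce}
For every $a>0$ there is a $k=k(a)$ such that the following holds for all fixed $\Sigma$ and $\beta\in(0,1)$, and all large powers of two $n$.
Let $D$ be the largest power of two that is at most $(\log n)^{1/3}$.
Let $C_0\subseteq\Sigma^D$ be $(\beta,\ell_{i-1},\ell_i)$-list recoverable for $i=1,\dots,k$.
Then an \acz{} circuit maps lists of size at most $\ell_0$ to lists of size at most $\ell_k$ in such a way that every word of $T_n(C_0)$ that is $\beta^2/2$-close to the old lists is $(\log n)^{-a}$-close to the new ones.
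\end{lemma}

\begin{proof}
We perform $k$ rounds, alternating between the two sides of the graph.
In a round, each vertex of the active side finds the words of $C_0$ that are $\beta$-close to the lists on its edges.
The new list of an edge consists of the symbols that these words place on it.
A vertex reads $o(\log n)$ bits, so a round is in \acz.
After round $i$ the lists have size at most $\ell_i$.

Fix a codeword $x$ that is $\beta^2/2$-close to the old lists.
An active vertex \emph{fails} if $x$ misses more than $\beta D$ of its lists.
Let $\sigma_i$ be the fraction of active vertices that fail in round $i$, so that $\sigma_1\leq\beta/2$.
After a round, $x$ misses only lists on edges at vertices that failed.
By~\eqref{eq:sampling} and induction, for large $n$,
\[
\sigma_{i+1}\leq(2\lambda/\beta)^2\sigma_i\leq D^{-c}\sigma_i .
\]
As $D\geq(\log n)^{1/4}$, it suffices to take $k=1+\lceil4a/c\rceil$.
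\end{proof}

For fixed $\Sigma$, a suitable $C_0$ can be found in time $\mathrm{poly}(n)$ by exhaustive search, provided that one exists.

\subsection{Locating the errors}

\begin{lemma}[Error location]\label{lem:locate}
There is an absolute constant $a$ such that, for all large powers of two $n$, there are an explicit code $C\subseteq\F_2^n$ of redundancy $o(n)$ and an \acp{} circuit with the following property.
Given $x+e$, where $x\in C$ and $|e|\leq n/(\log n)^a$, the circuit outputs a set of at most $n/\log n$ positions that contains the support of $e$.
\end{lemma}

\begin{proof}
Put $\alpha=(\log n)^{-2}$ and $\tau=\alpha^2/8$.
Let $D\geq D_0$ be the least power of two with $\lambda\leq\alpha/4$, so $D=(\log n)^{O(1)}$.
A Vandermonde matrix with $\lfloor\alpha D\rfloor$ rows over $\F_{2D}$ defines a binary code $C_0$ of length $D$, distance greater than $\alpha D$, and redundancy at most $\alpha D\log(2D)$.

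By an \emph{interval} we mean a dyadic subinterval of $[n]$ of length at least $D$.
Let $C$ consist of the words whose restriction to every interval $I$ lies in $T_{|I|}(C_0)$.
There are at most $\log n$ lengths, so the redundancy is at most $2\alpha n\log(2D)\log n=o(n)$.

Write $e_I$ for the restriction of $e$ to $I$.
Let $v_I$ be the number of vertices in the graph of $I$ at which $x+e$ violates $C_0$.
Clearly $v_I\leq2|e_I|$.
Conversely,
\begin{equation}\label{eq:test}
|e_I|\leq2\tau|I|\quad\Longrightarrow\quad|e_I|\leq2Dv_I .
\end{equation}
To see this, call a vertex heavy if it meets more than $\alpha D$ errors.
Each side has at most $|e_I|/(\alpha D)$ heavy vertices.
By~\eqref{eq:mixing}, the number of edges between heavy vertices is at most
\[
|e_I|\Big(\frac{|e_I|}{\alpha^2|I|}+\frac\lambda\alpha\Big)\leq\frac{|e_I|}2 .
\]
Every other error has an endpoint that is not heavy, and $C_0$ is violated there.
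This proves~\eqref{eq:test}.

The circuit computes all syndromes and estimates each $v_I$.
It \emph{accepts} $I$ if the estimate is at most $\tau|I|/(2D)$, and it outputs the union of the rejected intervals.

Take a position outside this union, and consider the intervals that contain it, from longest to shortest.
All of them are accepted.
The first satisfies $|e_I|\leq2\tau|I|$ if $a\geq5$.
Whenever an accepted interval satisfies this bound, \eqref{eq:test} improves it to $|e_I|\leq\tau|I|$, and so the next interval satisfies the bound too.
The last interval has length $D$ and $v_I\leq\tau/2<1$.
Hence it contains no error, by~\eqref{eq:test}.

A rejected interval has $2|e_I|\geq v_I>\tau|I|/(4D)$.
The rejected intervals of one length therefore cover at most $8D|e|/\tau$ positions.
The output has size at most $|e|(\log n)^{O(1)}$, and we choose $a$ accordingly.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:unique}}

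We first prove a version with polynomial size.

\begin{proposition}\label{prop:unique}
For every $\gamma\in(0,1/2)$ there is a $\delta>0$ such that, for all large $n$, an explicit code $C\subseteq\F_2^n$ of rate at least $1-\gamma$ is decoded from $\delta n$ errors by an explicit \acp{} circuit.
Its size is $n^{O(\log(1/\gamma))}$ and its depth is an absolute constant.
\end{proposition}

\begin{proof}
By shortening and rescaling $\gamma$, it suffices to obtain redundancy $O(\gamma n)$ when $n$ is a power of two.
By the Gilbert--Varshamov bound there is a $\beta=\gamma^{O(1)}$, which we take to be a power of $1/2$, such that binary codes of redundancy at most $\gamma D$ and distance greater than $2\beta D$ exist for all $D\geq\gamma^{-O(1)}$.
Such codes are $(\beta,1,1)$-list recoverable.

Let $C$ be the intersection of three codes.
The first is that of Lemma~\ref{lem:reduce}, with all $\ell_i=1$ and with the exponent $a$ of Lemma~\ref{lem:locate}.
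The second is that of Lemma~\ref{lem:locate}.
The third is that of Lemma~\ref{lem:erasure}, with degree $D=\gamma^{-O(1)}$.
The total redundancy is at most $4\gamma n+o(n)$.

Take $\delta=\beta^2/2$.
Lemma~\ref{lem:reduce} lowers the number of errors to $n/(\log n)^a$, where we read an empty list as the symbol $0$.
Lemma~\ref{lem:locate} turns these errors into at most $n/\log n$ erasures, and Lemma~\ref{lem:erasure} fills them in.
\end{proof}

To deduce Theorem~\ref{thm:unique}, let $t$ be a large constant and $m=\lfloor n^{1/t}\rfloor$.
Take the code of Proposition~\ref{prop:unique} with length $m$ and rate at least $1-\gamma/(2t)$, and let $\delta_0$ be its relative decoding radius.
Its $t$-th tensor power, padded with zeros to length $n$, has rate at least $1-\gamma$.

We encode and decode along one axis at a time.
This corrects a $\delta_0^t$ fraction of errors in the tensor power, by induction on $t$.
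Indeed, at most a $\delta_0$ fraction of the slices perpendicular to the last axis have an error fraction above $\delta_0^{t-1}$.
Once the slices are decoded, every line along the last axis has at most $\delta_0m$ errors.
The depth is $O(t)$, and the size is $tm^{t-1}m^{O(\log(t/\gamma))}$, which is at most $n^{1+\xi}$ for large $t$.
\qed

\section{List decoding}

\subsection{A tower of expanders}
Fix a power of two $\Delta\geq D_0$ with $\Delta^{-c}\leq1/2$.
Put $V_0=[N]$.
Given $V_j$, take the $\Delta$-regular expander on $V_j$, and let $V_{j+1}=V_j\times[\Delta]$ be its set of directed edges, which we call \emph{arcs}.
The arc $(v,i)$ has tail $v$.
Every vertex is the tail of $\Delta$ arcs and the head of $\Delta$ arcs.
We stop at a constant height $J$, and call the elements of $V_J$ \emph{blocks}.

For $x\in\Sigma^N$ and $v\in V_j$, define $x_v\in\Sigma^{2^j}$ recursively by $x_e=(x_{\mathrm{tail}(e)},x_{\mathrm{head}(e)})$.
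A block $u$ thus unfolds into a complete binary tree whose nodes at height $j$ are labelled by elements of $V_j$, and $x_u$ lists the symbols at its leaves.
Labels may repeat within a tree.
Every element of $V_j$ occurs exactly $(2\Delta)^{J-j}$ times in all the trees together.

\subsection{Weak checks}
Let $\Sigma=\F_2^s$ and $b=\lfloor\gamma s/\Delta^J\rfloor$.
For each block $u$, choose independently a uniformly random linear map $H_u:\Sigma^{2^J}\to\F_2^b$.
The code
\[
C_{\mathrm{weak}}=\{x\in\Sigma^N: H_ux_u=0\text{ for all }u\in V_J\}
\]
has redundancy at most $\gamma sN$.
Given lists $S_1,\dots,S_N$, and a block $u$ with leaves labelled $i_1,\dots,i_{2^J}$, define the local solution space
\begin{equation}\label{eq:Wu}
W_u=\ker H_u\cap\big(\operatorname{span}S_{i_1}\times\dots\times\operatorname{span}S_{i_{2^J}}\big).
\end{equation}
Spans and dimensions are over $\F_2$.

\begin{lemma}[Average dimension]\label{lem:thin}
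Let $\gamma\in(0,1)$, and let $s$ be so large that $b\geq\ell2^{J+1}+2$.
With probability at least $1-2^{-\ell sN}$, all choices of lists of size at most $\ell$ satisfy
\[
\Exp_{u\in V_J}\dim W_u\leq16\ell/\gamma .
\]
\end{lemma}

\begin{proof}
Fix the lists.
The product in~\eqref{eq:Wu} has dimension at most $d=\ell2^J$.
Any $h$ linearly independent vectors all lie in $\ker H_u$ with probability $2^{-bh}$, so $\Pr[\dim W_u\geq h]\leq2^{(d-b)h}$.
Hence
\[
\Exp_{H_u}2^{(b/2)\dim W_u}\leq\sum_{h\geq0}2^{(d-b/2)h}\leq2 .
\]
Put $K=16\ell/\gamma$, and note that $b|V_J|\geq\gamma sN/2$.
By independence and Markov's inequality,
\[
\Pr\Big[\sum_u\dim W_u>K|V_J|\Big]\leq2^{|V_J|(1-bK/2)}\leq2^{-bK|V_J|/4}\leq2^{-2\ell sN}.
\]
There are at most $2^{\ell sN}$ choices for the spans of the lists.
\end{proof}

The bound does not depend on $J$, and this is what lets us choose $J$ afterwards.

\subsection{Propagation}

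\begin{lemma}[Propagation]\label{lem:propagate}
Fix $\Sigma$, $K\geq1$, $\kappa\in(0,1)$ and $J\geq2K/\kappa$, and let $N$ be large.
There is an \acz{} circuit, of depth an absolute constant, with the following property.
Its input is a family of subspaces $W_u\subseteq\Sigma^{2^J}$, $u\in V_J$, of average dimension at most $K$.
Call $x\in\Sigma^N$ \emph{consistent} if $x_u\in W_u$ for all but a $(\log N)^{-2}$ fraction of the blocks.
The circuit outputs polynomially many words, and every consistent word is within distance $50\kappa N$ of one of them.

Moreover, any set of consistent words at pairwise distance greater than $100\kappa N$ has size $O(1)$.
\end{lemma}

\begin{proof}
\emph{Step 1: A level with few ambiguous arcs.}
For a node $z$ in the tree of $u$, let $W_{u,z}$ be the projection of $W_u$ to the leaves below $z$.
Let $d_j$ be the average of $\dim W_{u,z}$ over all blocks $u$ and all their nodes $z$ at height $j$.
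Since $d_0\geq0$ and $d_J\leq K$, some $j<J$ has
\[
d_{j+1}-d_j\leq K/J\leq\kappa/2 .
\]
Fix this $j$.
Call a node $(u,z)$ at height $j+1$ \emph{rigid} if the projections of $W_{u,z}$ to its two halves are both injective.
A projection that is not injective loses at least one dimension, so at most a $\kappa$ fraction of these nodes are not rigid.

Call an arc $e\in V_{j+1}$ rigid if it labels some rigid node.
In that case select the first such node $(u,z)$, and put $u(e)=u$ and $W_e=W_{u,z}$.
All arcs occur equally often, so at most a $\kappa$ fraction of them are not rigid.
For a rigid arc, either half of an element of $W_e$ determines the other half.

\emph{Step 2: A walk that mixes.}
Let $M=|V_j|$, and consider the following walk on $V_j$.
At a vertex $v$, choose uniformly one of the $2\Delta$ ends of arcs at $v$.
If the arc is rigid, cross it, and otherwise stay at $v$.
The transition matrix $P$ is symmetric.
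Let $A$ be the normalized adjacency matrix of the expander on $V_j$, and let $\nu(v)$ be the fraction of choices at $v$ that are not rigid.
Then $P\leq A+\operatorname{diag}(\nu)$ entrywise, and $\nu$ has average at most $\kappa$.

We claim that for some $k<k_0:=\lceil(\ln M)/\kappa\rceil$,
\begin{equation}\label{eq:mix}
\Pr_{r,v\in V_j}\Big[P^k(r,v)<\frac1{4M}\Big]\leq24\kappa .
\end{equation}
We use the entropy increment of the walk, as in~\cite{BDKY}.
The entropy $H$ of $P^k(r,\cdot)$, in nats, lies in $[0,\ln M]$.
So for some $k<k_0$, the distributions $p=P^k(r,\cdot)$ and $q=P^{k+1}(r,\cdot)$ satisfy $\Exp_r[H(q)-H(p)]\leq\kappa$.
Now
\[
H(q)-H(p)=\sum_{v,w}p(v)P(v,w)\ln\frac{p(v)}{q(w)}
\]
is the relative entropy between the distributions $p(v)P(v,w)$ and $q(w)P(v,w)$ on pairs.
It is therefore at least their squared Hellinger distance, $2-2\langle\sqrt p,P\sqrt q\rangle$.

Put $a_r=M^{-1/2}\sum_v\sqrt{p(v)}$.
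If $\Pi$ is the projection onto constant vectors, then $\|2A-\Pi\|\leq1$, so $2\langle\sqrt p,A\sqrt q\rangle\leq1+a_r$.
Using $2\sqrt{pq}\leq p+q$ for the diagonal term, we obtain
\[
H(q)-H(p)\geq1-a_r-\sum_v\nu(v)\big(p(v)+q(v)\big).
\]
Both $p$ and $q$ are uniform on average over $r$, so $\Exp_r(1-a_r)\leq3\kappa$.
Finally,
\[
\sum_v\big(\sqrt{p(v)}-M^{-1/2}\big)^2=2(1-a_r),
\]
and each $v$ with $p(v)<1/(4M)$ contributes more than $1/(4M)$ to this sum.
This proves~\eqref{eq:mix}.
Note that $j$ and $k$ depend only on the input, and not on a consistent word.

\emph{Step 3: Carrying a value.}
Choose a \emph{root} $r\in V_j$ and a \emph{guess} $g\in\Sigma^{2^j}$.
The walk starts at $r$ carrying $g$.
When it crosses a rigid arc $e$, it replaces its value by the unique value that completes it to an element of $W_e$, or by $0$ if there is none.

Fix a consistent word $x$, and call a rigid arc $e$ \emph{dirty} if $x_{u(e)}\notin W_{u(e)}$.
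Suppose that $g=x_r$.
As long as the walk has crossed no dirty arc, it carries $x_v$ whenever it is at $v$.

A block is selected by at most $2^J$ arcs, so the dirty arcs form an $O((\log N)^{-2})$ fraction of $V_{j+1}$.
If $r$ is uniform, then the arc chosen at each step is uniform.
The probability of crossing a dirty arc within $k=O(\log N)$ steps is thus $o(1)$.
Let $B(r,v)$ be the probability that the $k$-step walk from $r$ crosses a dirty arc and ends at $v$.
Then $M\cdot B(r,v)$ has average $o(1)$ over all pairs.
So $B(r,v)\leq1/(16M)$ for all but a $\kappa$ fraction of the pairs.

Together with~\eqref{eq:mix}, this shows that all but a $25\kappa$ fraction of the pairs $(r,v)$ are \emph{good}, in the following sense.
The $k$-step walk from $r$ with guess $x_r$ ends at $v$ with positive probability, and given that it does, it carries $x_v$ with probability at least $3/4$.
By Markov's inequality, at least half of the roots $r$ form a good pair with all but a $50\kappa$ fraction of the vertices $v$.

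\emph{Step 4: The circuit.}
The circuit tries all $j<J$, $k<k_0$, $r$ and $g$ in parallel.
There are $(2\Delta)^k=N^{O(1)}$ sequences of choices for the walk.
For a fixed sequence, the final position and value have a decision tree of depth $O(\log N)$, because each step inspects a constant number of the spaces $W_u$.
For each vertex $v$ and each value, the circuit estimates the number of sequences that end at $v$ with that value.
It lets $y_v$ be a value with the largest estimate.
The estimates are within a factor two, so $y_v=x_v$ when $g=x_r$ and $(r,v)$ is good.

Recall that $V_j=[N]\times[\Delta]^j$, and that the first symbol of $x_{(i,t)}$ is $x_i$.
For each $t\in[\Delta]^j$, the circuit outputs the word whose $i$-th symbol is the first symbol of $y_{(i,t)}$.
For the $j$ and $k$ found above, and for at least half of the roots, some choice of $g$ and $t$ gives a word within distance $50\kappa N$ of $x$.

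For these $j$ and $k$, each root yields at most $Q=\Delta^J|\Sigma|^{2^J}$ words.
If consistent words are pairwise more than $100\kappa N$ apart, then an output is within distance $50\kappa N$ of at most one of them.
So there are at most $2Q$ of them.
\end{proof}

\subsection{List recovery at high rate}
We need short codes whose list size does not depend on the alphabet.
The argument is that of Zyablov and Pinsker~\cite{ZP81}.

\begin{lemma}\label{lem:inner}
Let $\beta,\eps>0$, $D\geq1$ and $s\geq2\log(2\ell)/\eps$, and put $h=\lceil2(\ell+1)/\eps\rceil$.
The code in $(\F_2^s)^D$ defined by $\lceil(\beta+\eps)sD\rceil$ uniformly random parity checks is $(\beta,\ell,2^h)$-list recoverable with probability at least $1-2^{-sD}$.
\end{lemma}

\begin{proof}
We may assume that the lists are nonempty, so there are at most $2^{\ell sD}$ choices for them.
For each choice, at most $(2\ell)^D2^{\beta sD}\leq2^{(\beta+\eps/2)sD}$ words are $\beta$-close.
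The probability that, for some choice, $h$ linearly independent close words all lie in the code is at most $2^{\ell sD-\eps sDh/2}\leq2^{-sD}$.
\end{proof}

\begin{proposition}\label{prop:highrate}
For every $\gamma>0$ there is an $\eta>0$ such that the following holds for every $\ell$, every $s\geq s_0(\gamma,\ell)$ and all large $N$.
There is a code $C\subseteq(\F_2^s)^N$ of rate at least $1-\gamma$ that is $(\eta,\ell,O(1))$-list recoverable.
Given lists of size at most $\ell$, an \acp{} circuit of depth an absolute constant outputs polynomially many words that include all $\eta$-close codewords.
The code and the circuit can be sampled in polynomial time, with failure probability at most $2^{-N}$.
\end{proposition}

\begin{proof}
As before, it suffices to obtain redundancy $O(\gamma sN)$ when $\gamma$ is small and $N$ is a power of two.
We choose the constants in the following order.
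\begin{itemize}
\item Let $\delta=\delta(\gamma)$ come from Proposition~\ref{prop:unique}. Put $\kappa=\delta/100$ and $\eta=\gamma^2/2$.
\item Let $k=k(3)$ come from Lemma~\ref{lem:reduce}. Put $\ell_0=\ell$ and $\ell_i=2^{\lceil2(\ell_{i-1}+1)/\gamma\rceil}$ for $1\leq i\leq k$.
\item Put $K=16\ell_k/\gamma$ and $J=\lceil2K/\kappa\rceil$.
\item Take $s$ large enough for Lemmas~\ref{lem:thin} and~\ref{lem:inner} to apply to lists of size $\ell_k$.
\end{itemize}
Lemma~\ref{lem:inner} with $\beta=\eps=\gamma$, and a union bound over $i$, give a local code $C_0$ for Lemma~\ref{lem:reduce} of redundancy at most $3\gamma sD$.
Let $C_1$ be the code of Proposition~\ref{prop:unique} of length $sN$, regarded as a code over $\F_2^s$.
It corrects $\delta N$ symbol errors, so its distance exceeds $100\kappa N$.
The code
\[
C=T_N(C_0)\cap C_{\mathrm{weak}}\cap C_1
\]
has redundancy at most $8\gamma sN$.
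Assume that the conclusion of Lemma~\ref{lem:thin} holds for lists of size $\ell_k$.

The circuit applies Lemma~\ref{lem:reduce} to obtain new lists of size at most $\ell_k$.
From these it forms the spaces~\eqref{eq:Wu}, each of which depends on a constant number of bits.
Their average dimension is at most $K$.
It then applies Lemma~\ref{lem:propagate}, and runs the decoder of $C_1$ on every output.

Let $x\in C$ be $\eta$-close to the original lists.
It misses at most a $(\log N)^{-3}$ fraction of the new lists.
If it misses no list at a leaf of $u$, then $x_u\in W_u$.
This fails for at most a $2^J(\log N)^{-3}$ fraction of the blocks, so $x$ is consistent.
Hence some output of Lemma~\ref{lem:propagate} is within distance $50\kappa N\leq\delta N$ of $x$, and it is decoded to $x$.
The last sentence of that lemma bounds the number of such codewords.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:list}}

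We now apply the transformation of~\cite{AEL}.
Put $\rho=1-R-\eps/2$, and let $\eta$ come from Proposition~\ref{prop:highrate} with $\gamma=\eps/8$.
Take a bipartite expander with $n$ vertices on each side and a constant degree $D$ such that $\lambda\leq\eps\sqrt\eta/8$.

For all large $b$, Lemma~\ref{lem:inner} gives a code $C_{\mathrm{in}}\subseteq(\F_2^b)^D$ of rate at least $R+\eps/8$ that is $(\rho+\eps/8,\ell,\ell')$-list recoverable, with $\ell'$ independent of $b$.
Fix $b$ so large that $s'=\dim C_{\mathrm{in}}$ is at least $s_0(\eps/8,\ell')$.
Let $C_{\mathrm{out}}\subseteq(\F_2^{s'})^n$ come from Proposition~\ref{prop:highrate}, for lists of size $\ell'$.

Given a word of $C_{\mathrm{out}}$, encode its $i$-th symbol with $C_{\mathrm{in}}$ and write the result on the edges at the $i$-th left vertex.
Each right vertex then collects the values on its edges into one symbol of $\F_2^s$, where $s=bD$.
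The resulting code $C$ has rate at least $(R+\eps/8)(1-\eps/8)\geq R$.

Lists of size $\ell$ at the right vertices induce lists of size at most $\ell$ on the edges.
Each left vertex list recovers $C_{\mathrm{in}}$ from these, and obtains at most $\ell'$ outer symbols.
Suppose that a codeword of $C$ is $\rho$-close to the given lists.
By~\eqref{eq:sampling}, all but an $\eta$ fraction of the left vertices have at most $(\rho+\eps/8)D$ edges to right vertices where it misses.
The corresponding word of $C_{\mathrm{out}}$ is therefore $\eta$-close to the new lists.
By Proposition~\ref{prop:highrate}, there are at most $L=O(1)$ such codewords, and we can compute a polynomial number of candidates that includes them all.

It remains to prune the candidates.
Discard those that are not in $C_{\mathrm{out}}$, and encode the others.
Estimate the number of lists that each one misses, up to a factor $\rho/(1-R-\eps)>1$, and keep it if the estimate is at most $\rho n$.
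This keeps every $(1-R-\eps)$-close codeword, and it keeps only $\rho$-close ones.
Discard any survivor that equals an earlier one.
At most $L$ remain.
An \acz{} circuit can count exactly up to the constant $L$, and so it can move them to $L$ output positions.
\qed

\begin{proof}[Proof of Corollary~\ref{cor:singleton}]
Use the same transformation with $\rho=(1-R-\eps)/2$.
Let the outer code come from Theorem~\ref{thm:unique}, with length $s'n$, rate at least $1-\eps/8$ and size exponent $1+\xi/2$, and take $\eta=\delta$.
Let the inner code be a Reed--Solomon code of length $D$ and dimension $\lceil(R+\eps/8)D\rceil$.
It corrects a $\rho+\eps/8$ fraction of errors.
By~\eqref{eq:sampling}, decoding at the left vertices leaves at most a $\delta$ fraction of errors for the outer decoder.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:binary}]
For all large message lengths there are binary linear codes of rate $\Omega(\eps^2)$ that are list decodable up to radius $(1-\eps)/2$, with a list size $\ell$ that depends only on $\eps$~\cite{ZP81}.
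Use such a code to encode each symbol of a code from Theorem~\ref{thm:list} that has rate $\eps/2$ and recovers from lists of size $\ell$ up to radius $1-\eps$.
If at most a $1/2-\eps$ fraction of the bits are wrong, then the fraction of inner blocks with relative error above $(1-\eps)/2$ is at most $(1-2\eps)/(1-\eps)\leq1-\eps$.
So it suffices to list decode every inner block by table lookup and to apply Theorem~\ref{thm:list}.
\end{proof}

\end{document}
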